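\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\def\A{\mathbb{A}}
\def\FF{\mathbb{F}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\CO{\mathcal{O}}
\def\CK{\mathcal{K}}
\def\CA{\mathcal{A}}
\def\CH{\mathcal{H}}
\def\CM{\mathcal{M}}
\def\CR{\mathcal{R}}
\def\oo{\mathfrak{o}}
\def\GL{\mathrm{GL}}
\def\Fr{\mathrm{Fr}}
\def\Hom{\mathrm{Hom}}
\def\Gal{\mathrm{Gal}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{On families of degenerate automorphic forms on $\GL_n$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Automorphic forms on $\GL_n$ over a function field of characteristic $p$ are stratified by their degenerate Whittaker coefficients. We prove that every family in the stratum of a partition $\lambda$, over an Artinian ring of residue characteristic $\ell\neq p$, has an Arthur parameter of the shape prescribed by $\lambda$. There is no restriction on $\ell$ or on the level. For odd $\ell$ we deduce a complete classification of the Galois representations that occur in each stratum modulo $\ell$. This is a modular counterpart of the Moeglin-Waldspurger classification of the residual spectrum.
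\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the function field of a smooth, projective, geometrically connected curve $C$ over $\FF_q$, of characteristic $p$, and let $\A$ be its ring of adeles. A cusp form on $\GL_n(\A)$ is determined by its Whittaker coefficient. For a general automorphic form $f$ one also needs the degenerate Whittaker coefficients $W_\mu f$, indexed by the compositions $\mu$ of $n$. The largest $\mu$ for which $W_\mu f$ is nonzero is a partition, which we call the {\em type} of $f$.

For complex-valued forms the type reflects Arthur's $\mathrm{SL}_2$. Moeglin-Waldspurger~\cite{MW} show that the discrete spectrum consists of the Speh representations. Their parameters have the form $\sigma\otimes[j]$, where
$$[j]=\nu^{(1-j)/2}\oplus\nu^{(3-j)/2}\oplus\dots\oplus\nu^{(j-1)/2}$$
and $\nu$ is the cyclotomic character. Over number fields, the Fourier coefficients of these representations and of their isobaric sums are studied in~\cite{JL,LX}. Recently Gaitsgory, V.~Lafforgue and Raskin~\cite{GLR1,GLR2} used geometric Langlands to filter the everywhere unramified $\overline{\mathbb Q}_\ell$-valued automorphic functions on a reductive group by nilpotent orbits. They describe each graded piece by local systems for the reductive centralizer of the orbit.

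The local stratification is the subject of work of Girsch and Helm~\cite{GH}. In characteristic zero they identify the stratum of $\lambda$ with the category of modules over a commutative ring. The points of this ring are the multisegments whose segments of length $j$ have total rank $\lambda_j-\lambda_{j+1}$. They conjecture that the ring remains commutative, and is reduced and flat, with integral coefficients. Behind this lies the question of whether the link between degeneracy and Arthur parameters survives reduction modulo $\ell$, and survives in families.

We address the global form of this question. Let $\ell\neq p$ be any prime, and let $f$ be a Hecke eigenform of type $\lambda$ and arbitrary level, with values in $\overline\FF_\ell$. We prove (Theorem~\ref{thm:modular}) that its semisimple Galois representation has the form
$$\rho_f\cong\bigoplus_j\sigma_j\otimes[j],\qquad \dim\sigma_j=\lambda_j-\lambda_{j+1}.$$
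For odd $\ell$, every such representation arises from an eigenform of type $\lambda$. Our main result, Theorem~\ref{thm:main}, gives the same factorization for families over any Artinian ring, with Chenevier's determinants in place of representations. It also constructs a family from any collection of automorphic determinants of the right dimensions. We know of no earlier result of this kind for degenerate forms with torsion coefficients.

The characteristic zero methods do not apply here. There is no $L^2$-space, Satake parameters have no absolute value, and $\nu$ may be trivial. A torsion form is not known in advance to lift to a form of the same type. Nor do the unramified places suffice. They can only show that certain Hecke polynomials divide others, and this does not force one Galois representation to occur in another. For example, $1$ is an eigenvalue of every element of $\mathrm{SO}_3$.

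Our argument has two parts. In section~\ref{sec:eis} we run the Langlands-Shahidi method~\cite{Sh} with torsion coefficients, on Eisenstein series that are formal Laurent series. As in~\cite{CKPS}, a ramified twist removes the poles. The outcome is that the twisted $L$-functions attached to one row of $\lambda$ divide those attached to the previous row. The second part, Theorem~\ref{thm:divide}, is purely Galois-theoretic: if the character twists of the $L$-function of one determinant divide those of another, then the first determinant divides the second. Its proof shares no machinery with the rest of the paper, and is given in an appendix (section~\ref{sec:appendix}). The leading terms of $L$-values that we use there are modeled on the regulators of Gross~\cite{Gr}. The use of pairs of auxiliary primes linked by global duality goes back to Khare-Larsen-Ramakrishna~\cite{KLR}. The idea of recovering algebraic structure from universal twists is suggested by the local work of Helm-Moss~\cite{HM}.

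Section~\ref{sec:proof} contains two applications. The first is a multiplicity one theorem at maximal ideals that may be Eisenstein. The second is an $R=\TT$ theorem for degenerate strata, which gives in many cases the global analogue of the conjecture of~\cite{GH}. We do not prove that the determinants produced by Theorem~\ref{thm:main} are always automorphic. That is a question about generic forms, and we reduce the general $R=\TT$ statement to it. The local conjecture of~\cite{GH} is neither used nor proved here. The hypothesis that $\ell$ is odd enters only through Gaitsgory's theorem~\cite{Ga} on de Jong's conjecture, and only in converse statements.

\section{The type of an automorphic form} \label{sec:type}

Put $k=\overline\FF_\ell$, and let $\CO$ be the ring of integers of $\CK=W(k)[1/\ell,\sqrt q]$. We identify $\overline\CK$ with $\mathbb C$. For a place $v$ we use the usual notation $F_v$, $\oo_v$, $q_v$. Class field theory is normalized so that uniformizers correspond to geometric Frobenius elements $\Fr_v$. Thus $\nu$ is the idelic absolute value, and we write $\nu(t)=q^{-\deg t}$. Fix a nontrivial character $\psi:\A/F\to\CO^\times$. For a group $H$ put $[H]=H(F)\backslash H(\A)$. Since $p$ is invertible in $\CO$, we can integrate over unipotent groups with values in any $\CO$-module.

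Let $G_n=\GL_n$, with upper triangular unipotent subgroup $U_n$. A composition $\mu$ of $n$ determines a standard parabolic $P_\mu$, with Levi subgroup $M_\mu$ and modulus character $\delta_\mu$. It also determines the character $\psi_\mu(u)=\psi(\sum u_{i,i+1})$ of $U_n$, where the sum is over those $i$ that lie in the same block as $i+1$. We order compositions lexicographically. On partitions this refines the dominance order.

For an $\CO$-module $N$, let $\CA_n(N)$ be the space of functions $[G_n]\to N$ that are right invariant under some compact open subgroup. For $f\in\CA_n(N)$ set
$$W_\mu f(g)=\int_{[U_n]}f(ug)\psi_\mu(u)^{-1}\,du.$$
For a smooth $\CO[G_n(F_v)]$-module $V$, let $V^\mu$ be its module of $(U_n(F_v),\psi_\mu)$-coinvariants.

We recall the theory of derivatives (\cite{BZ}, section 3; \cite{Vi}, III.1), whose formal part is valid over $\CO$. We use the mirabolic subgroup $Q_n$ that fixes the first basis vector. Let $U^{(d)}$ be the unipotent radical of $P_{(1^d,n-d)}$, with the character $\psi(u_{12}+\dots+u_{d-1,d})$. The corresponding coinvariants $V^{(d)}$ form a $G_{n-d}(F_v)$-module. The functors $V\mapsto V^{(d)}$ are exact, and $V^\mu$ is their iterate. We need two further facts.
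\begin{enumerate}
\item[(D1)] Suppose that $V^{(j)}=0$ for $j>d$. For every submodule $Y$ of $V^{(d)}$ there is a $Q_n(F_v)$-submodule $V_Y$ of $V$ with $V_Y^{(d)}=Y$ and $V_Y^{(j)}=0$ for $j\neq d$.
\item[(D2)] If $\pi$ is irreducible over $k$ or $\overline\CK$, then the largest $\lambda$ with $\pi^\lambda\neq0$ is a partition, and $\pi^\lambda$ is one-dimensional (\cite{Ze}; \cite{MS}, section 9; see also \cite{GH}, sections 2 and 3).
\end{enumerate}

The following local-global principle is in the spirit of Howe's theory of rank. We need it for arbitrary coefficients.

\begin{lemma} \label{lem:LG}
Let $\lambda$ be a composition of $n$, and let $\mathcal V$ be the space of $f\in\CA_n(N)$ with $W_\mu f=0$ for all $\mu\geq\lambda$. Let $V$ be a smooth $\CO[G_n(F_v)]$-module such that the equivariant maps $V\to\mathcal V$ have no common kernel. Then $V^\mu=0$ for all $\mu\geq\lambda$.
\end{lemma}
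\begin{proof}
Let $f_d$ be the Fourier coefficient of $f$ along $U^{(d)}$. Fourier expansion along successive rows writes $f(g)$ as a finite sum of terms $f_d(\gamma g)$ with $\gamma\in Q_n(F)$. So $f$ vanishes on $Q_n(\A)$ if all the $f_d$ do. By induction, $f=0$ if all the $W_\mu f$ vanish.

We argue by induction on $n$, and may assume $V\neq0$. Let $d$ be maximal with $V^{(d)}\neq0$. Each $\alpha:V\to\mathcal V$ induces an equivariant map
$$\alpha':V^{(d)}\to\CA_{n-d}(N),\qquad x\mapsto\alpha(x)_d|_{G_{n-d}(\A)}.$$
Let $Y$ be the common kernel of the $\alpha'$. On $V_Y$ the linear form $x\mapsto\alpha(x)_j(1)$ factors through $V_Y^{(j)}$, so it vanishes for every $j$ and every $\alpha$. The set of maps $\alpha$ is stable under translation by $G_n(\A^v)$, and $V_Y$ is stable under $Q_n(F_v)$. Hence, for $x\in V_Y$, every $\alpha(x)_j$ vanishes on $Q_n(\A)$, and so $\alpha(x)(1)=0$. Translating $\alpha$ again, we see that $\alpha(x)$ vanishes on $G_n(\A^v)$. This group has dense image in $[G_n]$, by weak approximation. Thus $x=0$, and $Y=0$.

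If $d>\lambda_1$, or if $d=\lambda_1=n$, then all the coefficients of every $\alpha'(x)$ vanish. This contradicts $V^{(d)}\neq0$. If $d<\lambda_1$ there is nothing to prove. In the remaining case we apply the inductive hypothesis to $V^{(d)}$ and $(\lambda_2,\lambda_3,\dots)$.
\end{proof}

The {\em type} of a nonzero $f$ is the largest $\mu$ with $W_\mu f\neq0$. If $V$ is the $\CO[G_n(F_v)]$-module generated by $f$, then every value of $W_\mu f$ is a value of a linear map that factors through $V^\mu$. Together with the lemma, this gives:

\begin{cor} \label{cor:type}
For every place $v$, the type of $f$ is the largest $\mu$ with $V^\mu\neq0$.
\end{cor}

\section{Hecke algebras and determinants} \label{sec:hecke}

Fix a nonempty finite set $S$ of places, outside of which $\psi$ is unramified, and put $\Gamma_S=\pi_1(C\setminus S)$. Let $\CH_\mu=\bigotimes_{v\notin S}\CH_{\mu,v}$ be the spherical Hecke algebra of $M_\mu(\A^S)$ over $\CO$. By the Satake isomorphism, it is freely generated by the coefficients of Hecke polynomials $H_{i,v}(t)$, with their leading coefficients inverted. Here $H_{i,v}$ has degree $\mu_i$ and constant term $1$. The normalized constant term gives a map $\CH_n\to\CH_\mu$, which sends $H_v$ to $\prod_iH_{i,v}$.

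A {\em coefficient ring} is a commutative $\CO$-algebra of finite length. A {\em determinant} is a determinant of $\Gamma_S$ with open kernel, in the sense of~\cite{Ch}. Determinants can be multiplied, dualized, and twisted by characters. They are determined by their characteristic polynomials at Frobenius elements. Over $k$ they are the same thing as semisimple representations (\cite{Ch}, Theorem A).

For a compact open subgroup $J$ of $M_\mu(F_S)$, consider the $\CO$-valued functions on $[M_\mu]$ that have level $J$ at $S$ and are unramified elsewhere. Let $\TT_\mu(J)$ be the quotient of $\CH_\mu$ that acts faithfully on them. It then acts on such functions with values in any module. We call a map from $\CH_\mu$ to a coefficient ring {\em automorphic} if it factors through some $\TT_\mu(J)$.

A {\em cuspidal datum} is a cuspidal representation $\tau=\boxtimes_s\tau_s$ of a Levi subgroup of $M_\mu$, unramified outside $S$, with central character of finite order. For $X=(X_s)$ with $X_s\in\overline\CK^\times$, the Satake parameters of the twists $\tau_s\otimes X_s^{\deg\det}$ define a map $x(\tau,X):\CH_\mu\to\overline\CK$. L.~Lafforgue~\cite{La} shows that the $\tau_s$ correspond bijectively to the irreducible $\overline{\mathbb Q}_\ell$-representations of $\Gamma_S$ with determinant of finite order, and that they are tempered.

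\begin{prop} \label{prop:hecke}
\begin{enumerate}
\item The ring $\TT_\mu(J)$ is a finitely generated $\CO$-algebra, and is finite over $\CH_n$. Its defining ideal is the common kernel of the $x(\tau,X)$, as $X$ varies and $\tau$ runs over the finitely many cuspidal data that contribute at level $J$.
\item Let $\theta:\CH_\mu\to A$ be automorphic. There are a finite extension $\CO'$ of $\CO$, an integer $e$, and finitely many points $x=x(\tau,X)$ with $X_s\in\CO'^\times$, such that
$$\ker\theta\supseteq\bigcap_x x^{-1}(\ell^e\CO').$$
The $X$ may be chosen outside any given countable union of proper subvarieties.
\item For $\theta$ as in (2) there are determinants $\Sigma_i$ over $A$, of dimension $\mu_i$, with $\Sigma_i(1-t\Fr_v)=\theta(H_{i,v}(t))$ for all $v\notin S$.
\end{enumerate}
\end{prop}
\begin{proof}
Up to twist, finitely many cuspidal data contribute at level $J$; fix representatives. Their Satake parameters are units that are integral over some $\CO'$. We obtain a map
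$$\CH_\mu\to\mathbb B:=\prod_\tau\CO'[X_s^{\pm1}].$$
An element of its kernel kills all pseudo-Eisenstein series of level $J$. These are dense in $L^2$ (\cite{MW2}, II.1.12), so the element is zero in $\TT:=\TT_\mu(J)$. The converse holds because Eisenstein series are nonzero for generic $X$. Thus $\TT$ is a subring of $\mathbb B$. Each $X_s^{\pm\deg v}$ is integral over $\CH_{n,v}$, so $\mathbb B$ is finite over $\CH_{n,v}$. This proves (1).

Let $I$ be the kernel of $\TT\to A$. By Artin-Rees we have $\TT\cap I^c\mathbb B\subseteq I$ for some $c$. The ring $\mathbb B/I^c\mathbb B$ has finite length. So $I^c\mathbb B$ contains a power of $\ell$, and also, for each $\tau$ and $s$, a polynomial $\prod_i(X_s-x_{s,i})$ with $x_{s,i}\in\CO'^\times$. Only the residues of the $x_{s,i}$ matter here, provided that we take enough factors. We may therefore choose them algebraically independent over any given countable field. The quotient of $\mathbb B$ by these polynomials is an order in a finite product of copies of $\CO'$, and (2) follows.

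Each point $x$ gives representations of $\Gamma_S$ over $\CO'$, whose reductions modulo $\ell^e$ have open kernel. Consider the resulting determinants over $\prod_x\CO'/\ell^e$. By Chebotarev, all of their characteristic polynomials have coefficients in the image of $\CH_\mu$. They therefore descend to this image (\cite{Ch}, Corollary 1.14), through which $\theta$ factors.
\end{proof}

We will also use Xue's finiteness theorem (\cite{Xu}, the case of no legs). It says that for $u\notin S$, the free $\CO$-module on $[G_n]/JG_n(\prod_{v\notin S}\oo_v)$ is finitely generated over $\CH_{n,u}$.

Let $N$ have finite length, and let $f\in\CA_n(N)$ be unramified outside $S$. We say that $f$ is {\em Hecke-finite} if $\CH_nf$ has finite length. In that case, for every place $v$, the $\CO[G_n(F_v)]$-module generated by $f$ is killed by an ideal of finite colength of $\CH_{n,u}$, for $u\notin S\cup\{v\}$. It is admissible by Xue's theorem, and so it has finite length (\cite{Vi}, II.5.10). By Corollary~\ref{cor:type} and (D2), the type of $f$ is a partition.

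\section{Families of type $\lambda$} \label{sec:families}

Let $\lambda=(\lambda_1,\dots,\lambda_r)$ be a partition of $n$. Let $w$ be a left $(U_n,\psi_\lambda)$-equivariant function on $G_n(\A)$ that is unramified outside $S$. The algebra $\CH_\lambda$ acts on $w$, through its action on the functions $m\mapsto\delta_\lambda^{-1/2}(m)w(mg_S)$ on $M_\lambda(\A^S)$. By Shintani's formula~\cite{Shi}, there is a universal eigenfunction $\mathbf W_\lambda:G_n(\A^S)\to\CH_\lambda$ with $\mathbf W_\lambda(1)=1$. The function $w$ has eigenvalues $\theta$ if and only if
\begin{equation} \label{eq:eigen}
w(g_Sg^S)=\theta(\mathbf W_\lambda(g^S))\,w(g_S).
\end{equation}

The action of $\CH_{\lambda,v}$ extends to functions that are ramified at $v$. The integral Bernstein center $\mathfrak Z_v$ of $M_\lambda(F_v)$ acts on every smooth equivariant $w$, through the functions $m\mapsto\delta_\lambda^{-1/2}(m)w(mg)$. This action commutes with right translations. On unramified functions it induces all of $\CH_{\lambda,v}$, because the coefficients of the Hecke polynomials come from central elements (\cite{FS}, IX.5 and IX.7; see also~\cite{HM}). The values of $w$ factor through coinvariants, so we have:
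\begin{enumerate}
\item[(Z)] If $w$ lies in a $G_n(F_v)$-stable space $V$ of such functions over $k$ or $\overline\CK$, and $\dim V^\lambda=1$, then $\mathfrak Z_v$ acts on $w$ by the character through which it acts on $V^\lambda$.
\end{enumerate}

The following is a global version of the families of~\cite{GH}.

\begin{definition} \label{def:family}
Let $A$ be a coefficient ring and $\theta:\CH_\lambda\to A$ a homomorphism. A {\em family of type $\lambda$} with eigensystem $\theta$ is a Hecke-finite form $f$, with values in a finitely generated $A$-module $N$, such that:
\begin{enumerate}
\item $W_\mu f=0$ for all $\mu>\lambda$,
\item $W_\lambda f$ is an eigenfunction for $\CH_\lambda$ with eigenvalues $\theta$, and
\item no nonzero element of $A$ annihilates $W_\lambda f$.
\end{enumerate}
A map from $\CH_\lambda$ to a coefficient ring is {\em automorphic of type $\lambda$} if its kernel contains the kernel of the eigensystem of such a family.
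\end{definition}

Set $m_j=\lambda_j-\lambda_{j+1}$, with $\lambda_{r+1}=0$, and let $\mathbf m=(m_1,\dots,m_r)$. An {\em Arthur parameter of type $\lambda$} over $A$ is a tuple $D=(D_1,\dots,D_r)$ of determinants over $A$, with $\dim D_j=m_j$. It defines an eigensystem $\theta_D:\CH_\lambda\to A$ by
\begin{equation} \label{eq:arthur}
\theta_D(H_{i,v}(t))=\prod_{j\geq i}\big(D_j\otimes\nu^{\,i-(j+1)/2}\big)(1-t\Fr_v).
\end{equation}
The restriction of $\theta_D$ to $\CH_n$ corresponds to $\prod_jD_j\otimes[j]$. The same formula, with Hecke polynomials in place of the $D_j$, defines a map $\iota:\CH_\lambda\to\CH_{\mathbf m}$. This map is surjective, because the $i$th Hecke polynomial of $\CH_{\mathbf m}$ is a rescaling of $\iota(H_{i,v}(t))/\iota(H_{i+1,v}(q_vt))$. In particular $\theta_D$ determines $D$. We call $D_j$ {\em automorphic} if the corresponding map $\CH_{m_j}\to A$ is automorphic.

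\begin{thm} \label{thm:main}
Let $\ell\neq p$ be any prime, $\lambda$ a partition of $n$, and $A$ a coefficient ring.
\begin{enumerate}
\item If $\theta:\CH_\lambda\to A$ is automorphic of type $\lambda$, then $\theta=\theta_D$ for a unique Arthur parameter $D$ of type $\lambda$.
\item If $D$ is an Arthur parameter of type $\lambda$ and each $D_j$ is automorphic, then $\theta_D$ is automorphic of type $\lambda$.
\end{enumerate}
\end{thm}

Over $k$ no hypothesis on $W_\lambda f$ is needed. By Proposition~\ref{prop:hecke}, every nonzero $\CH_n$-eigenform $f\in\CA_n(k)$ has a semisimple Galois representation $\rho_f$.

\begin{thm} \label{thm:modular}
\begin{enumerate}
\item Let $f\in\CA_n(k)$ be an $\CH_n$-eigenform of type $\lambda$. Then $\rho_f\cong\bigoplus_j\sigma_j\otimes[j]$, for representations $\sigma_j$ of $\Gamma_S$ of dimension $\lambda_j-\lambda_{j+1}$.
\item Let $\ell$ be odd. Then every semisimple representation of this form is $\rho_f$ for some eigenform $f\in\CA_n(k)$ of type $\lambda$ that is unramified outside $S$.
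\end{enumerate}
\end{thm}

For $\lambda=(1,1)$ the form $f$ factors through the determinant, and these statements amount to class field theory. For $\lambda=(3,1)$, part (1) says in particular that a certain three-dimensional representation contains a certain character. This already cannot be detected from the eigenvalues of individual Frobenius elements. The proofs of both theorems are completed in section~\ref{sec:proof}.

\section{Eisenstein series and $L$-functions} \label{sec:eis}

By a {\em twist} we mean a triple $(B,\chi,S')$ of the following kind. The ring $B$ is the group ring over $\CO$ of a finite abelian $\ell$-group. The character $\chi:G_F\to B^\times$ has open kernel, and its reduction modulo the maximal ideal is ramified at some place $v_0\notin S$. The finite set $S'$ contains $S$ and the places where $\chi$ ramifies. For a determinant $\Delta$ over $A$ put
$$L^{S'}(\Delta\otimes\chi,X)=\prod_{v\notin S'}\Delta\big(1-\chi(\Fr_v)X^{\deg v}\Fr_v\big)^{-1}\in(A\otimes B)[[X]].$$

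Let $f$ be a family of type $\lambda$ with eigensystem $\theta$. Finitely many values $W_\lambda f(g_S)$ have no common annihilator in $A$. They are Whittaker coefficients of finitely many functions on $[M_\lambda]$, namely the constant terms of translates of $f$. So $\theta$ is automorphic, and Proposition~\ref{prop:hecke} gives determinants $\Sigma_1,\dots,\Sigma_r$ of dimensions $\lambda_1,\dots,\lambda_r$. The goal of this section is:

\begin{prop} \label{prop:LS}
For every $i<r$ and every twist, the power series
$$L^{S'}(\Sigma_i^\vee\otimes\chi,X)\big/L^{S'}(\Sigma_{i+1}^\vee\otimes\nu\chi,X)$$
is a polynomial in $X$.
\end{prop}

We will combine this with the following theorem, which is proved in the appendix.

\begin{thm} \label{thm:divide}
Let $\Delta_1$ and $\Delta_2$ be determinants over a coefficient ring $A$, of dimensions $a\geq b$. Suppose that $L^{S'}(\Delta_1\otimes\chi,X)/L^{S'}(\Delta_2\otimes\chi,X)$ is a polynomial for every twist. Then $\Delta_1=\Delta_2D$ for a determinant $D$ of dimension $a-b$.
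\end{thm}

We begin with a local lemma. Put $n=a+b$ and $P=P_{(1,n)}\subset G_{n+1}$. Let $w_j$ be the permutation matrix that takes $e_j$ to $e_1$ and preserves the order of the other basis vectors. Then $G_{n+1}$ is the union of the cells $Pw_jU_{n+1}$, and the cell with $j=n+1$ is open.

\begin{lemma} \label{lem:local}
Let $V$ be an $\CO[G_n(F_{v_0})]$-module of finite length, killed by a power of $\ell$ and generated by an unramified vector. Let $I_0$ be the normalized induction $\chi_{v_0}X^{\deg}\times V$, which is a module over $B[X^{\pm1}]$. Let $Y$ be a quotient of $I_0$ with $Y^{(a+1,b)}=0$. Then the sections supported on the open cell have image zero in $Y^{(a,b+1)}$.
\end{lemma}
\begin{proof}
By the Iwasawa decomposition, each Jacquet module of $V$ is generated by unramified vectors. So the units in the center of each Levi subgroup act trivially on the Jacquet modules of all subquotients of $V$.

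Let $Z$ be the prime-to-$\ell$ part of $\oo_{v_0}^\times$, embedded as scalars in the first block of $M_{(a,b+1)}$. Let $\mathcal J(Y)$ be the module of $Z$-invariants in $Y^{(a,b+1)}$. The functor $\mathcal J$ is exact. The Bruhat filtration of $I_0^{(a,b+1)}$ has two pieces. The open cell contributes $V^{(a,b)}\otimes B[X^{\pm1}]$, on which $Z$ acts trivially. The other piece comes from $V^{(a-1,b+1)}$, and $Z$ acts on it by the nontrivial character $\chi|_Z$. It therefore suffices to show that $\mathcal J(Y)=0$.

The module $\mathcal J(Y)$ is finitely generated over $B[X^{\pm1}]$. By Nakayama's lemma we may replace $Y$ by its reduction modulo a maximal ideal. Then $Y$ is a quotient of $\xi\times(V\otimes k)$, for a ramified character $\xi$. Let $\pi$ be an irreducible subquotient of $V$. By the first paragraph, the cuspidal support of $\pi$ contains no unramified twist of $\xi$. Products of irreducible representations supported on distinct cuspidal lines are irreducible (\cite{MS}, section 5), so $\xi\times\pi$ is irreducible. Thus $Y$ has finite length, with constituents of the form $\xi\times\pi$. For each of these, $\mathcal J(\xi\times\pi)\cong\pi^{(a,b)}$. By the Bruhat filtration this is a subquotient of $(\xi\times\pi)^{(a+1,b)}$, which is zero.
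\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LS}]
Put $a=\lambda_i$, $b=\lambda_{i+1}$ and $N_B=N\otimes B$. Write $\CR(X)$ for the ratio in question. Since $B$ is free over $\CO$, and by condition (3) of Definition~\ref{def:family}, it suffices to show that $\CR(X)W_\lambda f(g_S)\in N_B[X]$ for each $g_S$.

Merge the $i$th and $(i+1)$st blocks of $\lambda$. Take the normalized constant term of the translate $g_Sf$ along the resulting parabolic, and then take Whittaker coefficients at the identity in all the other blocks. This gives a form on $G_{a+b}$, which is Hecke-finite by Proposition~\ref{prop:hecke}(1). It satisfies conditions (1) and (2) of Definition~\ref{def:family} for the partition $(a,b)$, and its $(a,b)$-coefficient at $1$ is $W_\lambda f(g_S)$. We may thus assume that $\lambda=(a,b)$ and $g_S=1$, provided that we make no further use of condition (3).

Let $I$ be the representation of $G_{n+1}(F_{S'})$ induced from $\chi X^{\deg}$ and the $\CO[G_n(F_{S'})]$-module generated by $f$. Extend each $\Phi\in I$ by the unramified section outside $S'$, and regard it as a left $P(F)$-invariant function $G_{n+1}(\A)\to N_B[X^{\pm1}]$. Put
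$$E_\Phi(g)=\sum_{\gamma\in P(F)\backslash G_{n+1}(F)}\Phi(\gamma g).$$
The terms are indexed by the lines in $F^{n+1}$. Up to a bounded error, the power of $X$ in a term is the logarithmic height of its line with respect to $g$. There are finitely many lines of bounded height. So $E_\Phi$ is an element of $\CA_{n+1}(N_B((X)))$, and the usual unfolding is valid coefficient by coefficient.

For a composition $\kappa$ of $n$, let $\Phi_\kappa$ be the result of applying $W_\kappa$ to $\Phi$ along the Levi factor $G_n$. Let $u_j(x)$ be the unipotent matrix with entries $x_1,\dots,x_{j-1}$ above the diagonal in column $j$. The cell of $w_j$ contributes to $W_\mu E_\Phi$ only if $j$ is the last index of a block of $\mu$. Hence
\begin{equation} \label{eq:unfold}
W_\mu E_\Phi(g)=\sum_s\int_{\A^{j-1}}\Phi_{\mu-e_s}(w_ju_j(x)g)\,\psi_\mu(u_j(x))^{-1}\,dx,\qquad j=\mu_1+\dots+\mu_s,
\end{equation}
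where $\mu-e_s$ is obtained by lowering the $s$th part by one. By condition (1), $W_\mu E_\Phi=0$ if $\mu_1>a+1$. For $\mu=(a+1,b)$ only the term $s=1$ survives.

By \eqref{eq:eigen}, the function $\Phi_{(a,b)}$ is the product of its restriction to $G_{n+1}(F_{S'})$ and of unramified local factors. For $v\notin S'$ put $z_v=\chi(\Fr_v)X^{\deg v}$. Let $h_{1,v}$ and $h_{2,v}$ be the characteristic polynomials $\Sigma^\vee(1-t\Fr_v)$ for the two rows. The local integrals of $\Phi_{(a,b)}$ at $v$ are as follows.
\begin{enumerate}
\item[(a)] For $\mu=(a+1,b)$ and $j=a+1$, the integral is $h_{1,v}(q_v^{-1}z_v)$ times a specialization of the local factor of $\mathbf W_{(a+1,b)}(g)$. The latter is a Laurent polynomial in $X$.
\item[(b)] For $\mu=(a,b+1)$, $j=n+1$ and $g=1$, the integral is $h_{1,v}(q_v^{-1}z_v)\,h_{2,v}(q_v^{-1}z_v)/h_{1,v}(z_v)$.
\end{enumerate}
Indeed, these are identities of formal series whose coefficients are Laurent polynomials in the Satake parameters and $\chi(\Fr_v)$. They can thus be checked over $\mathbb C$, where they are the formulas of Gindikin-Karpelevich and Casselman-Shalika~\cite{CS}.

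At $S'$, the integral with $j=a+1$ is a Jacquet integral on $G_{a+1}(F_{S'})$. It factors through the Whittaker coinvariants of a representation induced from $G_1\times G_a$. By the Bruhat filtration, these coinvariants are spanned by sections supported on the open cell of $G_{a+1}$. For such sections the integral is over a compact set. Hence this factor is always a Laurent polynomial in $X$.

Now set
$$E^*_\Phi=\prod_{v\notin S'}h_{1,v}(q_v^{-1}z_v)^{-1}\cdot E_\Phi,$$
and let $\overline E_\Phi$ be its image in $\CA_{n+1}(N_B((X))/N_B[X^{\pm1}])$. We have shown that $W_\mu\overline E_\Phi=0$ for all $\mu\geq(a+1,b)$ and all $\Phi\in I$.

Choose $\Phi$ supported on the open cell of $G_{n+1}(F_{S'})$, with $\Phi(w_{n+1}u_{n+1}(x))=\mathbf 1_\Omega(x)f$. Here $\Omega$ is a compact open subgroup of $F_{S'}^n$ on which $\psi(x_n)$ is trivial. Let $V$ be the module generated by $f$ at $v_0$. Keeping the components of $\Phi$ away from $v_0$ fixed, we obtain an embedding of the module $I_0$ of Lemma~\ref{lem:local} into $I$. Let $Y$ be its image under $\overline E$. By Lemma~\ref{lem:LG} we have $Y^{(a+1,b)}=0$. So Lemma~\ref{lem:local} gives $W_{(a,b+1)}\overline E_\Phi(1)=0$.

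On the other hand, for this $\Phi$ and $g=1$, only the open cell contributes to \eqref{eq:unfold}. By (b),
$$W_{(a,b+1)}E^*_\Phi(1)=\operatorname{vol}(\Omega)\prod_{v\notin S'}\frac{h_{2,v}(q_v^{-1}z_v)}{h_{1,v}(z_v)}\cdot W_{(a,b)}f(1)=\operatorname{vol}(\Omega)\,\CR(X)\,W_{(a,b)}f(1).$$
The volume is a unit in $\CO$, so the proposition follows.
\end{proof}

\section{Construction of families} \label{sec:construction}

For the converse statements we use residual Eisenstein series in characteristic zero.

\begin{prop} \label{prop:construct}
Let $x=x(\tau,X):\CH_{\mathbf m}\to\CO'$ be a point with $X_s\in\CO'^\times$. Suppose that $X$ lies outside a certain countable union of proper subvarieties.
\begin{enumerate}
\item There are a finite free $\CO'$-module $N$ and an $\CH_n$-eigenform $E\in\CA_n(N)$ of type $\lambda$, such that $W_\lambda E$ has eigenvalues $x\circ\iota$.
\item There is an $\CH_n$-eigenform in $\CA_n(k)$ of type $\lambda$, whose eigenvalues are the reductions of those of $E$.
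\end{enumerate}
\end{prop}
\begin{proof}
For each factor $\tau_s$ that lies in the block $G_{m_j}$, take the residual representation with parameter $\tau_s\otimes[j]$ constructed in~\cite{MW}. Twist it by $X_s^{\deg\det}$, and let $\Pi$ be induced from the product of these representations. For $v\notin S$, the component $\Pi_v$ is induced from unramified characters $\xi\circ\det$ of groups $G_j(F_v)$, with $m_j$ such characters for each $j$. For $X$ outside a countable union of proper subvarieties, all of these $\Pi_v$ are irreducible~\cite{Ze}. We may also assume that the Eisenstein series is holomorphic at $X$ on all of $\Pi$, and nonzero on a section that is unramified outside $S$. Let $E$ be the Eisenstein series of that section.

By the Leibniz rule for derivatives, $\lambda$ is the largest composition with $\Pi_v^\lambda\neq0$. The line $\Pi_v^\lambda$ comes from the piece of the Jacquet module whose $i$th block contains the $i$th member $\xi\nu^{\,i-(j+1)/2}$ of each segment with $j\geq i$. So $E$ has type $\lambda$ by Corollary~\ref{cor:type}, and $W_\lambda E$ has eigenvalues $x\circ\iota$ by (Z). The $\CH_n$-eigenvalues of $E$ lie in $\CO'$. By Xue's theorem, the values of $E$ therefore span a finitely generated $\CO'$-submodule $N$ of $\overline\CK$. This proves (1).

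For (2), let $N_0\subseteq N$ be the span of the values of $W_\lambda E$, and fix $v\in S$. Let $V$ be the $\CO'[G_n(F_v)]$-module generated by $E$, and let $V_0$ be the submodule of forms with values in $N_0$. The quotient $V/V_0$ consists of forms with values in $N/N_0$ whose coefficients $W_\mu$ vanish for $\mu\geq\lambda$. By Lemma~\ref{lem:LG}, the map $V_0\to V^\lambda$ is onto. So each value $W_\lambda E(g_vg^v)$ equals $W_\lambda E'(g^v)$ for some $E'\in V_0$. Choose a surjection $N_0\to k$, and a value of $W_\lambda E$ that it does not kill. The image of the corresponding $E'$ is the required form.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:modular}} \label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (1) we may assume that $\theta$ is the eigensystem of a family, and that it is surjective. Apply Proposition~\ref{prop:LS} and Theorem~\ref{thm:divide}, and dualize. We find determinants $D_i$ of dimension $m_i$ with
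$$\Sigma_i=(\Sigma_{i+1}\otimes\nu^{-1})\cdot(D_i\otimes\nu^{(i-1)/2})\qquad(i<r).$$
Define $D_r$ by $\Sigma_r=D_r\otimes\nu^{(r-1)/2}$. Descending induction on $i$ now gives \eqref{eq:arthur}. Uniqueness was noted in section~\ref{sec:families}.

For (2), write $\theta_D=\theta'\circ\iota$ with $\theta':\CH_{\mathbf m}\to A$. By Proposition~\ref{prop:hecke}(1) and flatness, a Hecke algebra of $M_{\mathbf m}$ at a product level is the tensor product of the Hecke algebras of its factors. So $\theta'$ is automorphic. Choose $e$ and points $x$ as in Proposition~\ref{prop:hecke}(2), in such a way that Proposition~\ref{prop:construct} applies to each of them. Let $E_x$ be the resulting forms. For large $e'$, the annihilator in $\CO'$ of $W_\lambda E_x$ modulo $\ell^{e'}$ is contained in $\ell^e\CO'$. Let $f$ be the direct sum of the reductions of the $E_x$ modulo $\ell^{e'}$. Let $\CH_\lambda$ act on its module of values through the maps $x\circ\iota$, and pass to the submodule quotient ring determined by $W_\lambda f$ as follows.

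Let $I$ be the annihilator of $W_\lambda f$ in $\CH_\lambda$. It is contained in $\ker\theta_D$, but it need not annihilate the values of $f$. To arrange this, we first replace each $E_x$ by a form whose values span the same module as the values of its $\lambda$-coefficient. The proof of Proposition~\ref{prop:construct}(2) provides finitely many forms $E'$ with values in $N_0$ whose $\lambda$-coefficients together span $N_0$, and we take their direct sum. With this choice, an element of $\CO'$ annihilates $W_\lambda E_x$ modulo $\ell^{e'}$ exactly when it lies in $\ell^{e'}\CO'$. So we may take $e'=e$, and then $I=\bigcap_x(x\circ\iota)^{-1}(\ell^e\CO')$ annihilates all values of $f$. Thus $f$ is a family of type $\lambda$ over $\CH_\lambda/I$, and $I\subseteq\ker\theta_D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
For (1), put $w=W_\lambda f$. The algebra $\CH_\lambda$ acts on $w$ through some $\TT_\lambda(J)$, and $\CH_n$ acts by scalars. By Proposition~\ref{prop:hecke}(1), the quotient of $\CH_\lambda$ by the annihilator of $w$ is finite-dimensional. It is therefore generated by the $\CH_{\lambda,v}$ for $v$ in a finite set $S_0$.

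For $v\in S_0$, the $G_n(F_v)$-module generated by $w$ has finite length. Let $\pi$ be an irreducible submodule. Then $\pi^\lambda\neq0$, and $\pi^\mu=0$ for $\mu>\lambda$ by Corollary~\ref{cor:type}. By (D2) and (Z), the center $\mathfrak Z_v$ acts on $\pi$ by a character. Carry this out at each place of $S_0$ in turn. We obtain a form $f'$ in the $G_n(F_{S_0})$-span of $f$ such that $w'=W_\lambda f'$ is nonzero and is an eigenfunction for $\bigotimes_{v\in S_0}\mathfrak Z_v$.

Let $t$ be a Hecke operator away from $S\cup S_0$. There is an element $z$ of $\bigotimes_{v\in S_0}\mathfrak Z_v$ with $(t-z)w=0$. Since $t-z$ commutes with $G_n(F_{S_0})$, we also have $(t-z)w'=0$. So $t$ acts on $w'$ by a scalar, and $f'$ is a family of type $\lambda$ over $k$ for the set $S\cup S_0$. Theorem~\ref{thm:main} now gives the decomposition of $\rho_f$. The $\sigma_j$ are unramified outside $S$ because $\rho_f$ is.

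For (2), let $\ell$ be odd. By the theorems of de Jong~\cite{dJ} and Gaitsgory~\cite{Ga}, every irreducible representation of $\Gamma_S$ over $k$ lifts to characteristic zero; see \cite{Lu}, section 2, for this form of the statement. By~\cite{La}, the $\sigma_j$ thus arise from the reduction of a point $x(\tau,X)$ of $\CH_{\mathbf m}$. We may move $X$ within its residue class so that Proposition~\ref{prop:construct}(2) applies.
\end{proof}

We now give the two applications.

\begin{cor} \label{cor:free}
Let $\mathcal C$ be the free $\CO$-module on the isomorphism classes of rank $n$ vector bundles on $C$. Let $\TT$ be the algebra generated by the Hecke operators at all places, acting on $\mathcal C$. Let $\mathfrak m$ be a maximal ideal of $\TT$ that contains $\ell$. Suppose that its Galois representation has no nonzero subrepresentation of the form $\sigma\oplus(\sigma\otimes\nu)$. Then $\mathcal C_{\mathfrak m}$ is free of rank one over $\TT_{\mathfrak m}$.
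\end{cor}
\begin{proof}
The dual of $\mathcal C/\mathfrak m\mathcal C$ is the space of everywhere unramified $k$-valued eigenforms for $\mathfrak m$. By Theorem~\ref{thm:modular}, each nonzero element of this space has type $(n)$. So the space embeds in the space of unramified Whittaker eigenfunctions, which is one-dimensional. The module $\mathcal C_{\mathfrak m}$ is finitely generated by Xue's theorem, so it is cyclic. It is also faithful.
\end{proof}

The hypothesis here is global. It holds for many representations that are non-generic at every unramified place, such as $\operatorname{ad}^0\sigma\oplus\nu$ with $\sigma$ two-dimensional and $\operatorname{ad}^0\sigma$ irreducible.

Next fix an Arthur parameter $(\sigma_j)$ of type $\lambda$ over $k$, with each $\sigma_j$ automorphic. Let $R_j$ be the universal deformation ring over $\CO$ of the determinant of $\sigma_j$ (\cite{Ch}, section 3). Let $\TT_j$ be the inverse limit of its automorphic Artinian quotients. Let $\TT_\lambda$ be the inverse limit of the rings $\CH_\lambda/\ker\theta$, where $\theta$ runs over the deformations of the given eigensystem that are automorphic of type $\lambda$.

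\begin{cor} \label{cor:RT}
There are natural surjections
$$\widehat{\bigotimes}_j R_j\longrightarrow\TT_\lambda\longrightarrow\widehat{\bigotimes}_j\TT_j.$$
If $\lambda$ is rectangular, the second is an isomorphism. If $\ell$ is odd and each nonzero $\sigma_j$ is geometrically irreducible, then both are isomorphisms, and $\TT_\lambda$ is reduced and flat over $\CO$.
\end{cor}
\begin{proof}
The two surjections are the two parts of Theorem~\ref{thm:main}. If $\lambda$ is rectangular, then only $D_r$ occurs. It is a twist of $\Sigma_r$ by a power of $\nu$, and so it is automorphic.

Now let $\ell$ be odd and $\sigma_j$ geometrically irreducible. Let $R'$ be the ring of Frobenius-fixed deformations of its restriction to the geometric fundamental group. By Schur's lemma, $R_j\cong R'[[z]]$. The ring $R'$ is finite and flat over $\CO$ (\cite{dJ}, 3.14, and \cite{Ga}; see \cite{Lu}, Proposition 2.3). At a characteristic zero point $\sigma$, its tangent space is the space of Frobenius invariants in $H^1((C\setminus S)_{\overline\FF_q},\operatorname{ad}\sigma)$. This cohomology has positive weights~\cite{La,De}, so the tangent space is zero. Hence $R_j$ is flat and geometrically reduced. By~\cite{La}, its characteristic zero points are of the form $x(\tau,X)$ for finitely many $\tau$. Proposition~\ref{prop:hecke}(1) now gives $R_j=\TT_j$.
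\end{proof}

\section{Appendix: Proof of Theorem~\ref{thm:divide}} \label{sec:appendix}

The idea is to realize a large supply of $2\times2$ matrices over a group ring as leading terms of equivariant $L$-values. We may assume that $A$ is local, with $\ell^eA=0$. Let $\mathcal G$ be a finite quotient of $\Gamma_S$ through which $\Delta_1$ and $\Delta_2$ factor, and put $m=a-b$.

\subsection{Prerequisites}
A determinant of dimension $d$ evaluates every conjugation-invariant polynomial in several $d\times d$ matrices, compatibly with substitution. This follows from the theorems of Vaccarino (\cite{Ch}, Theorem 1.15) and Donkin~\cite{Do}. So $\Delta_i$ extends to $s\times s$ matrices over $A'[\mathcal G]$, for any commutative $A$-algebra $A'$. The extension is a multiplicative polynomial law of degree $s\dim\Delta_i$, and it satisfies the usual identities for determinants of block matrices. It extends further to endomorphisms of finitely generated projective modules, and to $K_1$.

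We use Witte's trace formula (\cite{Wi}, Theorem 1.1). Let $\CR$ be a finite $\ZZ_\ell$-algebra, and let $\mathcal F$ be a locally constant sheaf of free $\CR$-modules on an open subset $U$ of $C$. Write $\overline U$ for the base change of $U$ to $\overline\FF_q$. Then the Euler product of $\mathcal F$, taken in $K_1(\CR[[X]])$, is the inverse of the class of $1-X\Fr$ on $R\Gamma_c(\overline U,\mathcal F)$. We also use local and global duality, as in~\cite{Mi}.

\subsection{An acyclic Galois module}
Choose a finite field $\FF\subset k$ with more than $\max(4,2a)$ elements, and a generator $\zeta$ of $\FF^\times$. Then $\zeta$ and $\zeta^{-1}$ are not conjugate over $\FF_\ell$. We identify elements of $k$ with their Teichm\"uller lifts.

Choose a place $v_0\notin S$ such that $\oo_{v_0}^\times$ has a character onto $\FF^\times$. Extend this to a character $\eta:G_F\to k^\times$ of finite order. Let $S_1$ be the union of $S$ and the places where $\eta$ ramifies, and put $U=C\setminus S_1$. Define
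$$\rho:\pi_1(U)\to(W(k)/\ell^e)[\mathcal G]^\times,\qquad\rho(\gamma)=\eta(\gamma)[\gamma].$$
Let $R$ be the finite ring generated by the image of $\rho$. Let $\CM$ be $R$, regarded as a right $R$-module with $\pi_1(U)$ acting on the left through $\rho$. There is an element $\gamma_0$ of inertia at $v_0$ with $\rho(\gamma_0)=\zeta$.

After extension of scalars to $k$, the composition factors of $\CM$ are Galois conjugates of representations $\sigma\otimes\eta$, with $\sigma$ a simple $k[\mathcal G]$-module. Multiplying $\eta$ by $c^{\deg}$ scales the Frobenius eigenvalues on their cohomology. For all but finitely many $c\in k^\times$ we then have
\begin{equation} \label{eq:acyclic}
R\Gamma_c(U,\CM)=0,\qquad R\Gamma(F_z,\CM)=0\quad(z\in S_1).
\end{equation}
We make such a choice. It follows that $R\Gamma(U,\CM)=0$. By duality the same statements hold for $\CM^*=\Hom(\CM,\mu_{\ell^e})$.

Let $\mathfrak n$ be the ideal $(T,u)$ in a polynomial ring in two variables. Fix $e'\geq e$ so large that $(1+T)^{\ell^{e'}}\equiv1$ modulo $(\ell^e,T^{2a+1})$. Let $L$ be the extension of $F$ cut out by $\rho$ and $\mu_{\ell^{e'}}$. Fix a generator of $\mu_{\ell^{e'}}$, and use it to identify $\mu_{\ell^e}$ with $\ZZ/\ell^e$.

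An {\em auxiliary prime} is a place $v\notin S_1$ that splits completely in $L$, together with three choices: a decomposition group, a Frobenius lift $\sigma_v$ in it, and an inertia element $\tau_v$ that the tame character takes to the fixed generator. By \eqref{eq:acyclic} and the localization sequence, evaluation at $\tau_v$ gives isomorphisms
$$H^1(U\setminus v,\CM)\cong\CM,\qquad H^1(U\setminus v,\CM^*)\cong\CM^*.$$
Let $c_v$ be the class with $c_v(\tau_v)=1$. For $\phi\in\CM^*$, let $d_{v,\phi}$ be the class with $d_{v,\phi}(\tau_v)=\phi$. On $G_L$ these classes are equivariant homomorphisms. For auxiliary primes $v\neq w$ put
$$Y_{v,w}=\begin{pmatrix}c_v(\sigma_v)&c_w(\sigma_v)\\c_v(\sigma_w)&c_w(\sigma_w)\end{pmatrix}\in M_2(R).$$

\subsection{Pairs of auxiliary primes}

\begin{lemma} \label{lem:pairs}
There is an element $y\in R$ such that every matrix $\left(\begin{smallmatrix}y&x'\\x&y\end{smallmatrix}\right)$ with $x,x'\in R$ is of the form $Y_{v,w}$.
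\end{lemma}
\begin{proof}
Define a homomorphism $c'_v:G_L\to R$ by requiring that $\phi(c'_v(g))=d_{v,\phi}(g)(1)$ for all $\phi$. The local invariants of $c_w\cup d_{v,\phi}$ sum to zero, and by \eqref{eq:acyclic} only $v$ and $w$ contribute. The formula for the tame symbol gives $\phi(c_w(\sigma_v))=d_{v,\phi}(\sigma_w)(1)$. That is,
$$c_w(\sigma_v)=c'_v(\sigma_w).$$

The map $\phi\mapsto d_{v,\phi}$ commutes with the action of $R$ induced by right multiplication on $\CM$. Hence, for $\gamma\in G_F$,
$$(c_v,c'_v)(\gamma\tau_v\gamma^{-1})=\big(\rho(\gamma),\,\nu(\gamma)\rho(\gamma)^{-1}\big).$$
The additive span of these pairs is a subring of $R\times R^{\mathrm{op}}$ that surjects onto each factor. It contains $(\zeta,\zeta^{-1})$. The minimal polynomials of $\zeta$ and $\zeta^{-1}$ are coprime modulo $\ell$, so the subring contains $(1,0)$. It is therefore all of $R\times R^{\mathrm{op}}$.

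Now let $v_1,\dots,v_s$ be distinct auxiliary primes. The maps $c_{v_i}$ and $c'_{v_i}$ vanish on the inertia groups above $v_j$ for $j\neq i$. So together they map $G_L$ onto $R^{2s}$. By Chebotarev, there is a new auxiliary prime $w$ for which the $2s$ elements $c_{v_i}(\sigma_w)$ and $c_w(\sigma_{v_i})$ take any prescribed values.

Suppose that the lemma is false. Then for each $y$ there is a pair $(x_y,x'_y)$ that never occurs. Construct a sequence $v_1,v_2,\dots$ inductively, writing $y_i=c_{v_i}(\sigma_{v_i})$. At each stage choose $v_j$ so that, for every $i<j$, the off-diagonal entries of $Y_{v_i,v_j}$ are $x_{y_i}$ and $x'_{y_i}$. Since $R$ is finite, we have $y_i=y_j$ for some $i<j$. This is a contradiction.
\end{proof}

\begin{lemma} \label{lem:characters}
Let $v\neq w$ be auxiliary primes. There are a finite set $Z$ of places outside $S_1\cup\{v,w\}$, and characters $\kappa_T,\kappa_u:G_F\to\ZZ/\ell^{e'}$ unramified outside $Z\cup\{v,w\}$, such that:
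\begin{enumerate}
\item at both $v$ and $w$ we have $\kappa_T(\tau)=\kappa_u(\sigma)=1$ and $\kappa_T(\sigma)=\kappa_u(\tau)=0$, and
\item for $z\in Z$ we have $q_z\equiv1$ modulo $\ell^e$, and $1-\rho(\Fr_z)$ is invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\mu=\mu_{\ell^{e'}}$. The finite group $H^1(C\setminus\{v,w\},\mu)$ cuts out an abelian $\ell$-extension $L'$ of $F(\mu)$, which is unramified at $v_0$. Lift each $g\in\Gal(L'/F(\mu))$ to an element $\tilde g$ of $\ell$-power order in $\Gal(LL'/F(\mu))$. Choose a place $z$ whose Frobenius is conjugate to $\gamma_0\tilde g$, and let $Z$ be the set of these places. Condition (2) holds, because $\rho(\gamma_0\tilde g)$ is the product of $\zeta$ and a unipotent element.

The element $\gamma_0$ acts trivially on $L'$. So a class in $H^1(C\setminus\{v,w\},\mu)$ that is locally trivial at $Z$ vanishes on $G_{F(\mu)}$. Such a class is then locally trivial at $v$ and $w$. By Poitou-Tate duality, any prescribed local characters at $v$ and $w$ with values in $\ZZ/\ell^{e'}$ come from a global character unramified outside $Z\cup\{v,w\}$.
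\end{proof}

\subsection{The leading term}

\begin{prop} \label{prop:leading}
Let $Y=Y_{v,w}$. Then $\Delta_2(u-TY)$ divides $\Delta_1(u-TY)$ in $A[T,u]$.
\end{prop}
\begin{proof}
Take $Z$, $\kappa_T$ and $\kappa_u$ from Lemma~\ref{lem:characters}. Put $S'=S_1\cup Z\cup\{v,w\}$ and $U'=C\setminus S'$. Let $B=\CO[(\ZZ/\ell^{e'})^2]$, and let $\chi$ be the product of $\eta$ with the tautological character given by $(\kappa_T,\kappa_u)$. Then $(B,\chi,S')$ is a twist. We map $B$ to $A'=A[T,u]/\mathfrak n^{2a+1}$ by sending the two generators to $1+T$ and $1+u$.

Let $\CR=R[T,u]/\mathfrak n^{2a+1}$. Let $\mathcal F$ be the free $\CR$-module of rank one on which $\pi_1(U')$ acts through $\rho\cdot(1+T)^{\kappa_T}(1+u)^{\kappa_u}$. The curve $U'$ is affine, and $\gamma_0$ acts on $\mathcal F$ by $\zeta$. So $R\Gamma_c(\overline{U'},\mathcal F)$ is concentrated in degree one, and remains so after tensoring with any $\CR$-module. It is thus given by a finitely generated projective module $P$. By the trace formula,
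$$L^{S'}(\Delta_i\otimes\chi,X)=\Delta_i(1-X\Fr\mid P)\quad\text{in }A'[X].$$
Put $\varphi=1-\Fr$. Evaluating the hypothesis of Theorem~\ref{thm:divide} at $X=1$, we find that $\Delta_2(\varphi)$ divides $\Delta_1(\varphi)$ in $A'$.

The complex $\varphi:P\to P$, placed in degrees $1$ and $2$, computes $R\Gamma_c(U',\mathcal F)$. Modulo $\mathfrak n$ it computes $R\Gamma_c(U',\CM)$. Consider the triangle
$$R\Gamma_c(U',\CM)\to R\Gamma(U',\CM)\to\bigoplus_{z\in S'}R\Gamma(F_z,\CM).$$
Only $v$ and $w$ contribute to the third term. The localization sequence shows that $H^0(U',\CM)=0$, that $H^1(U',\CM)=c_vR\oplus c_wR$, and that the second map is bijective on $H^2$. Hence $H^1_c(U',\CM)$ is $H^0(F_v,\CM)\oplus H^0(F_w,\CM)=R^2$. Also, $H^2_c(U',\CM)$ is the quotient of $H^1(F_v,\CM)\oplus H^1(F_w,\CM)$ by $c_vR\oplus c_wR$. We identify it with $R^2$ by the map
\begin{equation} \label{eq:coker}
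(h_v,h_w)\mapsto\Big(h_z(\sigma_z)-\sum_{z'\in\{v,w\}}c_{z'}(\sigma_z)\,h_{z'}(\tau_{z'})\Big)_{z\in\{v,w\}}.
\end{equation}

Thus the kernel and cokernel of $\varphi$ modulo $\mathfrak n$ are free of rank two. Lifting direct sum decompositions of the source and target, we can write $\varphi$ as the direct sum of an isomorphism and a matrix $\Theta\in M_2(\mathfrak n\CR)$. The two decompositions differ by an automorphism of $P$. So $\Delta_i(\varphi)$ is a unit times $\Delta_i(\Theta)$.

Modulo $\mathfrak n^2$, the matrix $\Theta$ is the connecting map $H^1_c\to H^2_c$ for the extension $\mathcal F/\mathfrak n^2\mathcal F$. Up to sign, this map is compatible with the triangle above. So it takes the generator of $H^0(F_{z'},\CM)$ to the local class $T\kappa_T+u\kappa_u$ at $z'$. By \eqref{eq:coker} and Lemma~\ref{lem:characters}(1), we get
$$\Theta\equiv\pm(u-TY)\pmod{\mathfrak n^2}.$$

It follows that $\Delta_1(\Theta)$ and $\Delta_2(\Theta)$ have lowest homogeneous parts $\Delta_1(u-TY)$ and $\Delta_2(u-TY)$. These are monic in $u$, of degrees $2a$ and $2b$, so they are not zero divisors in $A[T,u]$. Write $\Delta_1(\Theta)=h\,\Delta_2(\Theta)$ in $A'$, and compare lowest homogeneous parts. This comparison is valid because $2a<2a+1$, and it proves the proposition.
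\end{proof}

\subsection{Proof of Theorem~\ref{thm:divide}}
For a matrix $Y$ write
$$\Delta_1(1-tY)/\Delta_2(1-tY)=\sum_{j\geq0}\Lambda_j(Y)\,t^j.$$
Each $\Lambda_j$ is a homogeneous polynomial law of degree $j$. By Proposition~\ref{prop:leading}, we have $\Lambda_j(Y_{v,w})=0$ for $j>2m$.

Let $y$ be as in Lemma~\ref{lem:pairs}. Let $x\in R$, and put $Y_x=\left(\begin{smallmatrix}0&x\\1&0\end{smallmatrix}\right)$. For all $c\in\FF$ and $j>2m$ we then have $\Lambda_j(y+cY_x)=0$. This is a polynomial in $c$ of degree at most $j$, and its coefficient of $c^j$ is $\Lambda_j(Y_x)$. The elements of $\FF$ have unit differences in $A$, and there are more than $2a$ of them. Hence $\Lambda_j(Y_x)=0$ for $2m<j\leq2a$. Since $\Delta_i(1-tY_x)=\Delta_i(1-t^2x)$, we obtain
$$\Lambda_j(x)=0\qquad\text{for }m<j\leq a\text{ and }x\in R.$$

The ring $R$ contains $\FF$ and a unit multiple of each element of $\mathcal G$. So $\Lambda_j$, which is a polynomial of degree $j\leq a$ in the coordinates on $A[\mathcal G]$, vanishes on a grid with more than $a$ points in each direction. It therefore vanishes identically. For the generic element $x$ of $A[\mathcal G]$ we deduce that
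$$\Delta_1(1-tx)=\Delta_2(1-tx)\sum_{j\leq m}\Lambda_j(x)\,t^j,$$
because both sides have degree at most $a$ in $t$ and they agree modulo $t^{a+1}$.

Put $D=(-1)^m\Lambda_m$. The coefficient of $t^a$ gives $\Delta_1=\Delta_2D$, and so $D(1)=1$. For independent generic elements $x$ and $x'$ we have
$$\Delta_2(x)\Delta_2(x')D(xx')=\Delta_1(xx')=\Delta_2(x)\Delta_2(x')D(x)D(x').$$
The polynomial $\Delta_2(x)$ is monic in the coordinate of the identity element, so it is not a zero divisor. Hence $D$ is multiplicative, and it is a determinant of dimension $m$. \qed

\end{document}
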